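\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notations}{Notations}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{abstract}
We construct an algebraic one-parameter maximal degeneration of quintic
threefolds whose Ricci-flat metrics, for all small positive values of
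the parameter, admit no special Lagrangian fibration over the
three-sphere by vanishing tori, even with singular fibers. Thus the
strong form of the Strominger-Yau-Zaslow conjecture fails for the
quintic.
\end{abstract}

\title[Quintics without special Lagrangian fibrations]{A maximal
degeneration of quintic threefolds without special Lagrangian torus
fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this paper we show that a Calabi-Yau toric hypersurface near a large
complex structure limit need not be fibered by special Lagrangian tori.
Haase and Zharkov \cite{HZ} match the part of such a hypersurface lying
away from a discriminant with a model torus bundle over a sphere. Their
metrics are not Ricci-flat, and they leave open what the Ricci-flat
metric does near the discriminant. Behind their model stands the
conjecture of Strominger, Yau and Zaslow \cite{SYZ}. In its strong form
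it says that, for the Ricci-flat metric, the {\it whole} manifold is
fibered over a sphere by special Lagrangian tori, some of them singular.
We disprove this for the quintic.

We construct an algebraic family of smooth quintics $Z_t\subset\PP^4$,
maximally degenerate at $t=0$, with vanishing torus class $\gamma$. For
all small $t>0$ the Ricci-flat metric of $Z_t$ has two properties:
\begin{itemize}
\item A component $R$ of the real locus is a special Lagrangian torus of
class $\gamma$ which meets arbitrarily small special Lagrangian
deformations of itself.
\item There is no special Lagrangian fibration of $Z_t$ over $S^3$ with
fibers of class $\gamma$, nor with fibers of comparable volume.
\end{itemize}
Fibrations are only required to be continuous. Their singular fibers may
be arbitrary special Lagrangian integral cycles, and the discriminant
may have codimension one, as Joyce \cite{Jo} predicts, provided it does
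not disconnect the base. The definition is in Section~\ref{sec:def} and
the precise result is Theorem~\ref{thm:main}.

The weak form of the conjecture asks for a fibration on most of the
volume. It holds for all polarized maximal degenerations by the work of
Li \cite{Li} and Blum and Liu \cite{BL}. Our example shows that this
fibration cannot always be completed. Doubts about the strong form go
back to \cite{Jo}. Matessi \cite{Ma} constructed special Lagrangian tori
meeting their deformations in germs of Calabi-Yau threefolds, and Yuan
\cite{Yu} found a K\"ahler form on $(\C^*)^2$, not Ricci-flat, with no
global fibration. Real quintics with a torus component were found by
Bryant \cite{Br}.

The proof has two halves. In Section~3 we show that a fibration would be
unique, hence preserved by the symmetries of $Z_t$, and Smith theory
then forces $R$ to be a fiber. In Section~4 we determine the Ricci-flat
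metric near one point of $R$. It is close to a family of Gibbons-Hawking
spaces, and the motion of their centers produces zeros of a harmonic
$1$-form on $R$. The argument says nothing about degenerations to the
union of the coordinate hyperplanes, which may well be fibered.

\begin{notations}
The following conventions hold throughout.
\begin{itemize}
\item In estimates $t>0$ is small and $T=\log(1/t)$.
\item $C$ and $\alpha$ are positive constants, large and small
respectively, which are independent of $t$ and may change from line to
line.
\item On a quintic $\{G=0\}$, $\Omega$ is the residue form,
$|\Omega|^2$ is the associated measure, and $\V=\int|\Omega|^2$. Norms
of homogeneous polynomials are Fubini-Study norms.
\item $\omega=\FS+dd^c\varphi$, $\sup\varphi=0$, is the Ricci-flat form
in the hyperplane class, so $\omega^3=5|\Omega|^2/\V$.
\item lc, slc and plt have their usual meanings. For these and for
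inversion of adjunction see \cite{Ko}.
\end{itemize}
\end{notations}

\section{The model: real quintics and their vanishing tori}

\subsection{The family}
Let $[x_0:w:u:a:b]$ be coordinates on $\PP^4$. We write polynomials in
the chart $x_0=1$ and use the same letters for their homogenizations.
Put
$$Y=w^2+u^2-3,\qquad f=Y^2+(a^2+b^2)^2-4a^2,$$
and let $K$ be the conic $\{Y=a=b=0\}$. In the coordinates $x=a+ib$,
$y=a-ib$, $\zeta=u+iw$, $\zeta'=u-iw$ we have
$$Y=\zeta\zeta'-3,\qquad f=Y^2+x^2y^2-(x+y)^2.$$
Let $\sigma$ be complex conjugation, and let $r_a,r_u$ change the sign of
$a$ and of $u$. A form is {\it even} if it is invariant under $r_a$ and
$r_u$. The quintic $x_0f$ belongs to the linear system
\begin{equation}\label{eq:system}
\ell_1Y^2+\ell_2Yb^2+\ell_3b^4+qa^2,
\end{equation}
where the $\ell_i$ are linear in $x_0,w,b$ and $q$ is an even cubic. Fix
a general real member $F$ of this system. Given an integer $M\ge1$, fix
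a general real even quintic $F'$, put $\tau=t^M$ and
$e^2=\eps^2(w^2+\tau^2)$, and let $Z_{t,\eps}$ be the zero set of
$$G=x_0\bigl(f-5e^2b^2+\eps^3\tau^2wb+4e^4\bigr)-tF+\eps^5F'.$$
The bracket is homogenized to degree four. We will study
$$Z_t=Z_{t,\eps}\ \text{ with }\ \eps=ct^N,\qquad\text{and}\qquad
W_t=Z_{t,0}.$$
Here $M$ is chosen large, then $N>4M$ is chosen large, and then $c>0$ is
chosen general. The central fiber $Z_0$ is the union of the hyperplane
$H=\{x_0=0\}$ and the quartic $Q=\{f=0\}$. Writing the equation of $W_t$
in the form \eqref{eq:system}, we set
$D=\ell_1q(\ell_2^2-4\ell_1\ell_3)$.

\begin{lemma}\label{lem:sing}
The variety $Z_0$ is slc. For small $t\ne0$ the quintic $Z_t$ is smooth,
and so is $Z_{t,\eps}$ for all small $\eps\neq0$. The quintic $W_t$ is
smooth off $K$. It is transversally $A_3$ along $K\setminus\{D=0\}$, and
has a Du Val section through each of the remaining points of $K$. In
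particular it has canonical singularities.
\end{lemma}
\begin{proof}
The critical values of $x^2y^2-(x+y)^2$ are $-4$ and $0$, the latter
only at the origin. Those of $(\zeta\zeta'-3)^2$ are $0$ and $9$. So
$Q\setminus H$ is singular only along $K$, where it is transversally
$A_3$. The surface $Q\cap H=\{(\zeta\zeta')^2+(xy)^2=0\}$ has normal
crossings except for four degenerate cusps $s^2+x^2y^2=0$. By inversion
of adjunction $(\PP^4,H+Q)$ is lc.

The base locus of the even quintics is the line $x_0=w=b=0$, and that of
\eqref{eq:system} is the union of this line and $K$. Along the line a
general member of either system has differential
$u^4\ell+u^2a^2\ell'+a^4\ell''$ with independent linear forms
$\ell,\ell',\ell''$, so it is smooth there. By Bertini's theorem $W_t$
is smooth off $K$. Also $Z_{1,1}$ is smooth, so $Z_{t,\eps}$ is smooth
outside an algebraic curve in the $(t,\eps)$-plane.

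Where $D\neq0$ the equation of $W_t$ is
\begin{equation}\label{eq:UV}
UV=(\ell_2^2-4\ell_1\ell_3)b^4,\qquad
U,V=2\ell_1Y+\ell_2b^2\pm2a\sqrt{-\ell_1q}.
\end{equation}
The zeros of $D$ on $K$ are simple. At a zero of $\ell_1$, of $q$, or of
$\ell_2^2-4\ell_1\ell_3$, cut by $\ell_1=Y$, by $q=b$, or by
$\ell_2^2-4\ell_1\ell_3=b$. The result has type $D_4$, $D_5$, or $A_4$,
respectively.
\end{proof}

\subsection{Volumes}
We recall how fiber integrals are estimated (cf.\ \cite{BJ}). Let
$\mathcal Y$ be a normal family of quintics $Y_s$ over a disc, and let
$\Delta$ be a real combination of divisors or ideal sheaves, with norm
$|\Delta|$. On a log resolution $\int_{Y_s}|\Delta|^{-2}|\Omega|^2$
becomes a sum of monomial integrals. Hence, if it is finite for general
$s$, it is $O(|s|^{-C})$. It is $O(|s|^{-2}|\log|s||^3)$ if
$(\mathcal Y,\Delta)$ is lc, $O(|\log|s||^3)$ if
$(\mathcal Y,Y_0+\Delta)$ is lc, and $O(1)$ if the last pair is plt.

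Fix a general point of $\PP^4$, and let $G'$ be the derivative of $G$ in
its direction.

\begin{lemma}\label{lem:vol}
On $Z_t$ we have $\V=O(T^3)$. There is $\kappa>0$, independent of $N$,
such that
\begin{equation}\label{eq:Lp}
\int|G'|^{-\kappa}|\Omega|^2\le t^{-3}
\end{equation}
holds on $Z_t$, on $W_t$ and, for fixed $t$, on $Z_{t,\eps}$ for all
small $\eps$.
\end{lemma}
\begin{proof}
The first claim holds because $Z_0$ is slc. Let $\mathcal Z$ be the
total space over the $(t,\eps)$-plane, near $Z_0$, and let
$E=\{\eps=0\}\subset\mathcal Z$. All fibers are slc, so $\mathcal Z$
forms an lc pair with the preimage of any two transversal smooth curves.
Therefore an lc center of $(\mathcal Z,E)$ dominates either the plane or
the line $\eps=0$. The general fiber is smooth over the plane and
canonical over the line. So $(\mathcal Z,E)$ is plt, and
$(\mathcal Z,E+\kappa\dv G')$ is plt for some $\kappa>0$.

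By Bertini's theorem the pair remains lc when $E$ is replaced by the
general member $\{\eps=ct^N\}$ of the pencil spanned by $\eps$ and
$t^N$. By adjunction the integral in \eqref{eq:Lp} is $O(t^{-2}T^3)$ on
both $W_t$ and $Z_t$. For fixed $t$ the plt property bounds
$\int|G'|^{-2\kappa}|\Omega|^2$ as $\eps\to0$. Hence $\V$ and the
integral in \eqref{eq:Lp} are continuous at $\eps=0$.
\end{proof}

\subsection{The vanishing torus and the real torus}
Put $(z_1,z_2,z_3)=(y,x,\zeta)$. Over the region
$C\le|z_j|\le t^{-1/25}$ the equation $G=0$ has exactly one solution $Y$
with $|Y+ixy|<|xy|/2$, by Rouch\'e's theorem. Let $\U\subset Z_t$ be the
part of this sheet on which
$$\log|z_j|\in I_j=\Bigl[\frac{jT}{100},\frac{(j+\frac12)T}{100}\Bigr],
\qquad j=1,2,3.$$
On $\U$ we have $Y=-ixy(1+o(1))$ and
\begin{equation}\label{eq:toric}
\Omega=\pm\frac i8(1+o(1))\,\frac{dz_1}{z_1}\wedge\frac{dz_2}{z_2}
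\wedge\frac{dz_3}{z_3}.
\end{equation}
Thus $\V\asymp T^3$, which means that the degeneration is maximal
\cite{BJ}, and $\U$ carries a definite fraction of the volume. The {\it
vanishing class} $\gamma\in H_3(Z_t,\Z)$ is the class of the tori
$\{|z_j|=\mathrm{const}\}$ in $\U$, oriented so that
$\int_\gamma\Omega\to\pi^3$.

Let $R$ be the set of real points of $Z_t$ in the ball of radius $10$ in
$\R^4$, and let $R_+=R\cap\{a\ge0\}$. Since $\sigma$ is an
antiholomorphic isometry, $R$ is special Lagrangian. We orient it by
$\Omega$.

\begin{lemma}\label{lem:torus}
$R$ is a three-torus, $R_+\cong T^2\times[0,1]$, and $[R]=\gamma$.
\end{lemma}
\begin{proof}
Let $S\subset\C^3$ be the surface $Y^2+x^2y^2=(x+y)^2$. It is the
quotient of $(Q\setminus H)\cap\{|\zeta|=|\zeta'|\}$ by the circle of
rotations of $(w,u)$. Its real locus $S(\R)$ consists of two spheres,
$a\ge0$ and $a\le0$, touching at the $A_3$ point. At $t=0$ the set $R$
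becomes $R_0=S(\R)\times S^1$.

Consider the tube
$\mathcal N=Z_t\cap\{|\zeta|=|\zeta'|,\ |(Y,a,b)|\le r\}$ with small
fixed $r$. Slice it by $\arg\zeta$, and in each slice divide $(Y,a,b)$
by $(e^2,e^2,e)$, with $e$ evaluated on $K$. The equation becomes
$$4a^2-Y^2=b^4-5b^2+kb+4+o(1),\qquad
k=\frac{\tau^2w}{(w^2+\tau^2)^{3/2}}.$$
Since $|k|<1/2$, the quartic has four simple real roots. So the slices
are $A_3$ Milnor fibers. The real part of a slice is a torus with two
holes, which $a=0$ cuts into two pairs of pants. Outside $\mathcal N$
each hole is closed by a disc. Deforming $k$ to $0$ trivializes this
bundle over the circle. This proves the first two claims.

The formulas
\begin{gather*}
x=\tfrac12(1+m)(n+n^{-1}),\qquad y=x/m,\\
Y=\tfrac1{4i}(2+m+m^{-1})(n^2-n^{-2})
\end{gather*}
define a birational morphism $(\C^*)^2\to S$, with inverse $m=x/y$,
$n=(xy+iY)/(x+y)$. It pulls $dx\wedge dy/Y$ back to
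$i\,d\log m\wedge d\log n$, and maps the unit torus onto $S(\R)$ with
degree one. Where $|x|\gg|y|\gg1$ and $Y\approx-ixy$ we have
$n\approx2y$. So the torus $\gamma_S=\{|x|,|y|=\mathrm{const}\}$ in this
region is homologous to $S(\R)$ in $S$. The link of the singular point
is a rational homology sphere, hence $\sigma_*\gamma_S=\gamma_S$ in
$H_2(S\setminus0,\Q)$.

Take preimages of these two homologies in $\{|\zeta|=|\zeta'|\}$ and
deform them into $Z_t$ away from $K$. We find that
$\sigma_*\gamma=\gamma$ and that $[R]-\gamma$ comes from
$H_3(\mathcal N)$. The vanishing spheres of a slice lie over the real
segments between the roots, and $\sigma$ reverses their orientations. So
$\sigma$ acts by $-1$ on $H_3(\mathcal N)$, while it fixes $[R]-\gamma$.
Since $H_3(Z_t,\Z)$ has no torsion, $[R]=\gamma$.
\end{proof}

\section{Fibrations, involutions and the real torus}

\subsection{Special Lagrangian fibrations}\label{sec:def}
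A {\it special Lagrangian cycle} is a nonzero integral $3$-current
without boundary which is calibrated by the real part of a constant
multiple of $\Omega$. Its phase and its mass are determined by its
homology class.

\begin{defn}
A {\it special Lagrangian fibration} of $Z_t$ is a weakly continuous
family $\{L_\beta\}_{\beta\in S^3}$ of homologous special Lagrangian
cycles whose supports partition $Z_t$, and such that the set $B_0$ of
those $\beta$ for which $L_\beta$ is a smooth embedded torus of
multiplicity one is dense and connected.
\end{defn}

By the monotonicity formula the projection $Z_t\to S^3$ is continuous.
Let $\mathcal M$ be the space of embedded special Lagrangian tori of
class $\gamma$. By McLean's theorem \cite{Mc} it is a $3$-manifold: the
tori near $L\in\mathcal M$ are graphs of closed $1$-forms, one in each
small cohomology class, and these are harmonic to first order.

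\begin{lemma}\label{lem:component}
For a fibration of class $\gamma$, the set $B_0$ is open in $S^3$ and is
a connected component of $\mathcal M$. Two such fibrations with a common
smooth fiber have the same fibers.
\end{lemma}
\begin{proof}
By Allard's theorem a special Lagrangian cycle of class $\gamma$ which
is weakly close to $L\in\mathcal M$ is a smooth graph over $L$. So $B_0$
is open, and $B_0\to\mathcal M$ is a continuous injection. Its image is
open by invariance of domain, and closed because $S^3$ is compact. The
set of all fibers is the weak closure of this component.
\end{proof}

\subsection{A flat region}
The next lemma is close to the results of \cite{Li}. We give a direct
proof, since we need the flat region to lie in $\U$.

\begin{lemma}\label{lem:flat}
There are points $p_t\in\U$ such that, along subsequences and in the
coordinates $z_j/z_j(p_t)$, the spaces $(Z_t,T\omega,p_t)$ converge
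smoothly to $(\C^*)^3$ with a translation invariant metric. For small
$t$ at most one special Lagrangian cycle of class $\gamma$ passes
through $p_t$, and any such cycle is a smooth torus in $\U$.
\end{lemma}
\begin{proof}
We use the metric $T\omega$. Its total volume is of order $T^3$, and
hyperplane sections have volume of order $T^2$. By \eqref{eq:toric} its
volume form is comparable on $\U$ to the Euclidean one in the
coordinates $\log z_j$.

{\it Step 1: the base points.} The fibers of $(z_i,z_j)$ are plane
quintics, of area $5T$. Hence the Euclidean trace of the metric has
integral $O(T^3)$ over $\U$. Divide the part of $\U$ over the middle
thirds of the $I_j$ into cubes of unit size. On half of them the trace
has bounded integral, so the average distance between two points of the
cube is bounded. We get a set of volume at least $T^3/C$ of points $p$
for which $B(p,C)$ contains half of the cube of $p$. (This device is
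used in \cite{RZ,LTo}.)

Let $h_j\colon Z_t\to I_j$ be $\log|z_j|$ truncated at the ends of
$I_j$. The current $dd^ch_j$ is a difference of two averages of
hyperplane sections. So $\Delta h_j$ has total variation $O(T^2)$, and
$\int|\nabla h_j|^2=O(T^3)$. Let $h_j'$ be the heat flow of $h_j$ at
time $\sqrt T$. By Bochner's formula
$$\int|\nabla h'|^2=O(T^3),\qquad
\int\bigl(|h-h'|+|\nabla^2h'|^2\bigr)=O(T^{5/2}).$$
Add to the last integrand the volume measures of the hyperplane sections
$z_j=0,\ \infty,\ \exp(\min I_j),\ \exp(\max I_j)$. This gives a measure
$\nu$ of mass $O(T^{5/2})$. The metric is doubling, so the weak maximal
inequality lets us choose $p=p_t$ as above such that
$$\nu(B)\le T^{-1/4}\Vol B,\qquad \int_B|\nabla h'|^2\le C\Vol B$$
for every ball $B$ centered at $p_t$.

{\it Step 2: the limit.} Take a pointed Gromov-Hausdorff limit $X$. It
is non-collapsed. By \cite{CC,CCT} its singular set is closed and has
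dimension at most two, its regular part $X^\circ$ is connected with
metric completion $X$, and the convergence is smooth on $X^\circ$. By
the Poincar\'e inequality $h_j-h_j(p_t)$ converges in
$L^1_{\mathrm{loc}}$ to a function with parallel gradient on $X^\circ$.

By Lelong's lower bound for the volume of a divisor, the chosen
hyperplane sections eventually miss each compact subset of $X^\circ$.
There $z_j/\exp(\max I_j)$ and $\exp(\min I_j)/z_j$ omit $0,1,\infty$
and tend to $0$ in measure. By Montel's theorem they tend to $0$ locally
uniformly. A large connected compact subset of $X^\circ$ meets the cube
of $p_t$, so it eventually lies in $\U$, and $h_j=\log|z_j|$ on it. Thus
the $z_j/z_j(p_t)$ converge to a holomorphic map
$z\colon X^\circ\to(\C^*)^3$ with parallel forms $d\log z_j$. These are
independent by \eqref{eq:toric}. So $z$ is a local isometry for an
invariant metric. It is injective, being a limit of injective maps.

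Extend $z$ to a $1$-Lipschitz map on $X$. The image of the singular set
has dimension at most two. Hence almost every segment starting at a
point of $z(X^\circ)$ avoids it and lifts to $X^\circ$. Therefore $z$ is
an isometry of $X$ onto $(\C^*)^3$, and $X=X^\circ$. The limit K\"ahler
form is exact, so the tori $\{|z_j|=\mathrm{const}\}$ are special
Lagrangian.

{\it Step 3: the cycles.} A cycle as in the statement has bounded mass.
By monotonicity its support misses the boundary of some bounded region
$\{|\log|z_j/z_j(p_t)||<r\}$. The part inside is a nonzero calibrated
cycle, so its class is a positive multiple of $\gamma$, and it is the
whole cycle. The limit minimizes mass in the class $\gamma$ in the flat
product $T^3\times\R^3$, so it is the flat torus through the base point.
The convergence is smooth by Allard's theorem. If there were two such
tori, we could write one as a normal graph over the other and normalize.
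The limit would be a nonzero harmonic $1$-form on a flat torus vanishing
at a point, which is impossible.
\end{proof}

\subsection{Involutions of the base}
We use Smith's theorem \cite{Sm} on continuous involutions of $S^3$. The
fixed set of a nontrivial orientation preserving involution is empty or
a circle. That of an orientation reversing one is two points or a
$2$-sphere. In the last case we call the involution a {\it reflection};
it exchanges the two sides of the sphere.

\begin{prop}\label{prop:fiber}
For small $t$, the torus $R$ is a fiber of every special Lagrangian
fibration of $Z_t$ of class $\gamma$.
\end{prop}
\begin{proof}
By Lemmas~\ref{lem:component} and~\ref{lem:flat} the fibration is
unique. The commuting isometries $r_a$, $r_u$, $\sigma$ and
$\sigma'=\sigma r_ar_u$ preserve $R$, hence $\pm\gamma$. So they permute
the fibers and act continuously on the base. The first two preserve the
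orientation of $Z_t$ and change the sign of $\operatorname{Re}\Omega$.
The last two do the opposite. Hence all four reverse the orientation of
the connected open set $B_0$, and so that of $S^3$.

The fixed sets of $r_a$ and $r_u$ in $Z_t$ contain complex surfaces, so
they do not lie in two fibers. The fixed set of $\sigma'$ is special
Lagrangian, so its volume is measured by $\int|\Omega|$. Near
$H\setminus Q$ it converges to the real projective space where $a=ia'$
and $u=iu'$ are imaginary, and $|\Omega|$ converges to the density
$$\bigl((w^2-u'^2)^2+(b^2-a'^2)^2\bigr)^{-1}.$$
The integral of this density diverges along four lines, whereas
$\int_\gamma\Omega$ is bounded. So this fixed set does not lie in two
fibers either. Thus $r_a,r_u,\sigma'$ act on $S^3$ as reflections.

Their pairwise products $r_ar_u$, $\sigma r_u$, $\sigma r_a$ move $\U$
off itself: the first exchanges $|x|$ and $|y|$, and the others
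conjugate $Y/xy$. So they move the fiber through $p_t$, and act
nontrivially on $S^3$.

If one of the three reflections exchanged the sides of another, their
fixed spheres would coincide. Their product would then fix a $2$-sphere,
contrary to Smith's theorem. Hence $\sigma=r_ar_u\sigma'$ exchanges the
sides of $\Fix r_a\subset S^3$, and $\Fix\sigma\subset\Fix r_a$. If
$\Fix\sigma$ were a sphere, $\sigma r_a$ would fix it, which is again
impossible. So $\Fix\sigma$ consists of two points.

The connected set $R$ therefore lies in the support of one fiber. This
fiber has density at least one and the same mass as $R$, so it equals
$R$.
\end{proof}

\section{Geometry of the Ricci-flat quintics}

In this section $C$ and $\alpha$ are also independent of $N$. So a
quantity of size $t^{-C}\eps^\alpha$ can be made smaller than any given
power of $t$ by increasing $N$. We call such a quantity {\it
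negligible}.

\subsection{Polynomial bounds}

\begin{prop}\label{prop:bounds}
On a smooth $Z_{t,\eps}$ with $|\eps|\le t$ satisfying \eqref{eq:Lp} we
have $|\varphi|\le CT$ and
$$\omega\ge t^C\FS,\qquad|\nabla\varphi|_\omega\le t^{-C},\qquad
\Vol B(p,r)\ge t^Cr^6\quad(r\le1).$$
\end{prop}
\begin{proof}
We have $1/C\le\V\le Ct^{-3}$. On a fixed coordinate cube near the
regular part of $Z_0$ the trace of $\omega$ has bounded integral. As in
Lemma~\ref{lem:flat}, some ball of radius $C$ has volume at least $t^C$.
Volume grows at least linearly in a Ricci-flat manifold, so the diameter
is at most $t^{-C}$. The Bishop-Gromov inequality gives the last
estimate.

Next we bound $\varphi$ in $L^1$ on compact subsets of the regular part
of $Z_0$, which we regard as subsets of $Z_{t,\eps}$. A general plane
through a singular point of $Z_0$ meets the singular locus in a finite
set. The maximum principle on nearby plane sections shows that
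$\sup\varphi\ge-C$ on a fixed compact set of regular points. The regular
part has two components. Since $\varphi\le0$ is
$\FS$-plurisubharmonic, it is bounded in $L^1_{\mathrm{loc}}$ on one of
them.

Near a general point of $H\cap Q$ the equation is $s_1s_2=t$, in
coordinates $s_1,\dots,s_4$ which converge as $t\to0$. Add to $\varphi$
a bounded potential of $\FS$, and average over the circle
$|s_1|=\exp(l)$ and over a polydisc in $(s_3,s_4)$. The result is a
convex function of $l$ on an interval of length $T+O(1)$. It is bounded
on a unit interval at one end, so it is at least $-CT$ everywhere.
Therefore $\varphi$ is $O(T)$ in $L^1_{\mathrm{loc}}$ on both
components.

Let $\varpi\colon Z_{t,\eps}\to\PP^3$ be the projection from the point
defining $G'$, so that $|\Omega|^2\asymp|G'|^{-2}\varpi^*\FS^3$. Let
$\hat\varphi$ be the sum of $\varphi$ over the fibers of $\varpi$. Up to
a bounded function it is $5\FS$-plurisubharmonic. Moreover
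$\sup\hat\varphi\ge-CT$ and $\varphi\ge\hat\varphi\circ\varpi$. Skoda's
inequality on $\PP^3$ gives $\int\exp(-\alpha\hat\varphi)\le t^{-C}$. By
H\"older's inequality and \eqref{eq:Lp}, after decreasing $\alpha$,
$$\int\exp(-\alpha\varphi)\,\omega^3\le t^{-C}.$$
Let $\Delta=\tr_\omega dd^c$. Since
$\Delta\varphi=3-\tr_\omega\FS\le3$, the function $\exp(-\alpha\varphi)$
is a subsolution of $\Delta+3\alpha$. The mean value inequality on unit
balls bounds it by $t^{-C}$. So $\varphi\ge-CT$.

By the Chern-Lu inequality, $\Delta\log\tr_\omega\FS\ge-A\tr_\omega\FS$
with an absolute constant $A$. The maximum principle applied to
$\log\tr_\omega\FS-(A+1)\varphi$ gives $\tr_\omega\FS\le t^{-C}$.
Finally $|\nabla\varphi|\le C(\sup|\varphi|+\sup|\Delta\varphi|)$ on a
closed Ricci-flat manifold.
\end{proof}

We will use the polynomial form of Calabi's estimate \cite{SW}. If a
Ricci-flat K\"ahler metric on the unit ball lies between $\Lambda^{-1}$
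and $\Lambda$ times the Euclidean one, then each of its derivatives is
$O(\Lambda^C)$ on the half ball.

Let $\eps\to0$ at fixed $t$ (cf.\ \cite{RZ}). The potentials converge on
the regular part of $W_t$ to a bounded solution of the Monge-Amp\`ere
equation. This is the unique singular Ricci-flat metric
$\omega_0=\FS+dd^c\varphi_0$ of \cite{EGZ}. So
\begin{equation}\label{eq:W}
|\varphi_0|\le CT,\qquad\omega_0\ge t^C\FS.
\end{equation}
As $W_t$ does not involve $M$, neither do these constants. By a theorem
of Li and Tian \cite{LT} (see also \cite{GP}), $\omega_0$ is a smooth
orbifold metric at all quotient singularities of $W_t$.

\subsection{Comparison of the potentials}
Let $d=|Y|+|a|+|b|$, which is comparable to the distance from $K$, and
let $d'=d+|D|$. Consider a point of $W_t$ near $K$ with $|D|\ge s$. On
the Fubini-Study ball of radius $s/C$ about it, \eqref{eq:UV} defines an
orbifold cover with functions
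$$v_1^4=U,\qquad v_2^4=V,\qquad v_1v_2=(\ell_2^2-4\ell_1\ell_3)^{1/4}b.$$
The cover is a smooth Ricci-flat manifold, and by \eqref{eq:W} it
contains a relatively compact geodesic ball of radius $t^Cs$. The
gradient estimate for harmonic functions \cite{CY} gives
\begin{equation}\label{eq:grad}
|\nabla v_1|_{\omega_0}+|\nabla v_2|_{\omega_0}\le(ts)^{-C}.
\end{equation}

\begin{lemma}\label{lem:cutoff}
For small $s$ there is a Lipschitz function $\chi\colon W_t\to[0,1]$,
equal to $0$ on $\{d\le s^C\}$ and to $1$ on $\{d\ge2s\}$, with
$\int|\nabla\chi|^2\omega_0^3\le t^{-C}s^\alpha$.
\end{lemma}
\begin{proof}
We claim that
$$\int_{W_t}(d')^{-2-\alpha}|\Omega|^2+
\int_{W_t}d^{-7/4}(d')^{C}|\Omega|^2\le t^{-C}.$$
It suffices to check finiteness for general $t$. At a zero of $d'$ there
is a Du Val section, which forms a plt pair with $W_t$. So the log
discrepancy of each divisor over this point exceeds the order of the
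maximal ideal along it. This gives the first integral. The second is
finite for large $C$, because $d\ge|v_1v_2|/C$ at an $A_3$ point.

Take $\chi=\chi_0(d'/s)\chi_0(d/r)$ with $r=s^k$, where $\chi_0$ passes
from $0$ to $1$ on $[1,2]$. By \eqref{eq:W} the gradient of the first
factor contributes at most $t^{-C}s^\alpha$. The gradient of the second
matters only on $\{d'\ge s,\ d\le2r\}$. This set has volume at most
$(ts)^{-C}r^{7/4}$, and $|D|\ge s/2$ on it. The functions $Y,a,b$ are at
least quadratic in $v_1,v_2$, and $|v_i|\le Cd^{1/4}$. So
\eqref{eq:grad} gives $|\nabla d|\le(ts)^{-C}r^{1/4}$ there. The
contribution is at most $(ts)^{-C}r^{1/4}$, and we take $k$ large.
\end{proof}

Let $o\in K$ be the point $(w,u,a,b)=(0,\sqrt3,0,0)$.

\begin{prop}\label{prop:compare}
After adding a constant to $\varphi_0$, the following holds in a fixed
neighborhood of $o$. For each $p\in Z_t$ there is $p'\in W_t$ at
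negligible Fubini-Study distance from $p$ such that
$\varphi(p)-\varphi_0(p')$ is negligible.
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:cutoff} with $s$ a small power of $\eps$, and let
$r=s^C$ be its inner radius. By the \L ojasiewicz inequality the
gradient of the equation of $W_t$ is at least $(td)^C$. So over
$W_t\cap\{d\ge r\}$ the quintic $Z_t$ is a normal graph. The graph map
$\Psi$ preserves the complex structure, $\FS$ and $\Omega$ up to errors
$(td)^{-C}\eps$. Both Ricci-flat metrics lie between $t^C\FS$ and
$(td)^{-C}\FS$ there, so each derivative of $\varphi$ and $\varphi_0$ is
at most $(td)^{-C}$.

We have $|G'|\le C(d+\eps)$. By \eqref{eq:Lp}, for $\rho\ge\eps$,
\begin{equation}\label{eq:tube}
\int_{\{d\le\rho\}}|\Omega|^2\le Ct^{-3}\rho^\kappa
\end{equation}
on both quintics. So their total masses $\V$ differ negligibly. For
$\Theta=\varphi\circ\Psi-\varphi_0$ it follows that
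$\omega_0+dd^c\Theta$ is positive on $\{d\ge r\}$, and that
$(\omega_0+dd^c\Theta)^3/\omega_0^3-1$ is negligible. By the inequality
of arithmetic and geometric means,
$\Delta_{\omega_0}\Theta\ge-t^{-C}\eps^\alpha$.

Multiply by $\chi^2(\Theta+CT)\ge0$ and integrate by parts. By
Lemma~\ref{lem:cutoff}, $\int\chi^2|\nabla\Theta|^2\omega_0^3$ is
negligible. Interpolation with the bound on second derivatives gives
$|\nabla\Theta|\le(td)^{-C}\eps^\alpha$ on $\{d\ge4s\}$. This is
negligible on $\{d\ge\rho/C\}$ if $\rho$ is a sufficiently small power of
$\eps$. Near $o$, any two points of $\{d\ge\rho\}$ are joined in this
set by a path of bounded length. So $\Theta$ is constant there up to a
negligible error.

Finally, by \eqref{eq:tube} and the lower bound on volumes of balls,
every $p\in Z_t$ is at negligible $\omega$-distance from
$\{d\ge2\rho\}$. Over such a distance $\varphi$ and the position in
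$\PP^4$ change negligibly, by Proposition~\ref{prop:bounds}.
\end{proof}

We now rescale at $o$. The Morse lemma with parameters and Weierstrass
preparation give holomorphic coordinates $U,V,b,w$ near $o$, real on real
points and depending holomorphically on $(t,\eps)$, in which
$$Z_{t,\eps}=\Bigl\{UV=\prod_{i=1}^4(b-b_i(w))\Bigr\},\qquad
W_t=\{UV=b^4\}.$$
We may assume that $r_a$ sends $(U,V)$ to $(-V,-U)$, and that $U+V$ is
$a$ times a positive unit.

By \eqref{eq:grad} and the volume equation, $\omega_0$ lies between $t^C$
and $t^{-C}$ times the Euclidean metric on the cover with coordinates
$v_1,v_2,w$. So its potential has third derivatives at most $t^{-C}$. By
symmetry the quadratic Taylor polynomial of the potential is
$$\operatorname{Re}(c_0+c_1w+c_2w^2+c_3b)+
\lambda_1\bigl(|U|^{1/2}+|V|^{1/2}\bigr)+\lambda_2|w|^2,$$
with $t^C\le\lambda_i\le t^{-C}$. All these constants are independent of
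$M$.

Put $\Lambda=\lambda_1/(2\lambda_2\tau^2)$ and $\eta=\Lambda\eps\tau$.
{\it From now on $U,V,b,w$ denote the rescaled coordinates}
$\Lambda^2U,\Lambda^2V,\Lambda b,w/\tau$. Subtract the pluriharmonic
part above from the potential of $\omega$, divide by $\lambda_2\tau^2$,
and call the result $\psi$. Choose $M$ so large that the rescaled Taylor
remainder tends to zero. Then choose $N$ so large that $\eta$ and the
rescaled errors of Proposition~\ref{prop:compare} tend to zero. Uniformly
on bounded subsets of $Z_t$ we obtain
\begin{equation}\label{eq:cone}
\psi=2\bigl(|U|^{1/2}+|V|^{1/2}\bigr)+|w|^2+o(1).
\end{equation}
For $w$ near the real axis the roots are $b_i=\eta(\beta_i(w)+o(1))$,
where the $\beta_i(w)$ are the four distinct roots of
\begin{equation}\label{eq:roots}
\beta^4-5(w^2+1)\beta^2+w\beta+4(w^2+1)^2.
\end{equation}

\subsection{The Gibbons-Hawking region}
We recall the potential of the Gibbons-Hawking metric on the surface
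$UV=\prod(b-b_i)$ (cf.\ \cite{Hi}). Define a real function $\mu$ by
$$|U|^2=\prod(\rho_i+\mu),\quad|V|^2=\prod(\rho_i-\mu),\quad
\rho_i=\sqrt{\mu^2+|b-b_i|^2},$$
and let $\Phi=\sum\rho_i$. The Legendre transform of $\Phi$ in the
variable $\log|U|^2$ is $\sum(\mu\log(\rho_i+\mu)-\rho_i)$, which is
harmonic in $(\mu,b)$. Hence, for constant roots,
$(dd^c(\Phi+|w|^2))^3$ is a universal multiple $dV_0$ of
$|dU\wedge db\wedge dw/U|^2$. The quotient metric on the $(\mu,b)$-space
is $\sum\rho_i^{-1}$ times a Euclidean one. When all roots vanish,
$\Phi=2(|U|^{1/2}+|V|^{1/2})$ and $2\mu=|U|^{1/2}-|V|^{1/2}$.

The function $\Phi$ is smooth in $(U,V,b,b_1,\dots,b_4)$ away from the
singular points of the surfaces. It is homogeneous of degree one if
$U,V$ have weight $2$ and $b,b_i$ weight $1$. We let the roots be
multiples of quadruples in a fixed compact set of distinct numbers. Then
the metric has bounded geometry at the scale $\sqrt\Phi$.

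We will use Savin's theorem \cite{Sa} in the following form. On a ball,
let a plurisubharmonic function be $C^0$-close to a given smooth
strictly plurisubharmonic one, and let their Monge-Amp\`ere densities be
smoothly close. Then the functions are $C^{2,\alpha}$-close on a smaller
ball, with a linear estimate. The iteration below follows the scheme of
Chiu and Sz\'ekelyhidi \cite{CS}.

\begin{defn}
Fix $\delta_0>0$. A {\it configuration of size} $(\eta,\delta)$ consists
of a hypersurface $UV=\prod(b-\eta\beta_i(w))$ in the polydisc of radius
$2$, a holomorphic function $J$ on the polydisc with $J(0)=1$, and a
smooth plurisubharmonic solution of $(dd^c\psi)^3=|J|^2dV_0$ on
$\{\Phi+|w|^2<1\}$. We require $\beta$ to be holomorphic, $\beta(0)$ to
lie in the fixed compact set, and
$$|\psi-\Phi-|w|^2|\le\delta,\qquad
|\beta-\beta(0)|+|J-1|\le\delta_0\delta.$$
\end{defn}

By the smoothness and homogeneity of $\Phi$, for $A,A'\in[\frac12,2]$ the
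form $dd^c(A\Phi+A'|w|^2)$ on a configuration is positive, and its cube
is
\begin{equation}\label{eq:MA}
A^2A'(1+O(\delta_0\delta))\,dV_0.
\end{equation}

\begin{lemma}\label{lem:improve}
There are $\theta,\delta_0>0$ with the following property. If
$\eta,\delta\le\delta_0$, a configuration of size $(\eta,\delta)$ becomes
one of size $(\lambda\theta^{-2}\eta,\delta/2)$ when $\psi$ is replaced
by $\theta^{-2}\psi$ minus a pluriharmonic function, and the coordinates
by
$$\bigl(\lambda^2\nu\theta^{-4}U,\ \lambda^2\nu^{-1}\theta^{-4}V,\
\lambda\theta^{-2}b,\ \lambda^{-1}\theta^{-1}w\bigr),$$
for suitable real numbers $\lambda,\nu=1+O(\delta)$.
\end{lemma}
\begin{proof}
For small $\theta$ the condition on $\beta$ and $J$ follows from the
Schwarz lemma. For the condition on $\psi$ we argue by compactness. Take
a sequence of configurations with $\delta_0\to0$, and put
$h=(\psi-\Phi-|w|^2)/\delta$. By Savin's theorem and \eqref{eq:MA}, a
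subsequence converges on the regular part of $\{UV=b^4\}$ to a harmonic
function $h_\infty$ bounded by $1$. This extends to a smooth
$\Z_4$-invariant harmonic function of $(v_1,v_2,w)$.

We claim that the convergence is uniform up to the axis. Let
$|w_0|\le1/2$, let $h_0$ be the value of $h_\infty$ on the axis at $w_0$,
and fix a small $s$. On the domain $\{\Phi\le s^4,\ |w-w_0|\le s\}$ put
$$g=Cs+3s^{-2}\bigl(|w-w_0|^2-\Phi+s^4\bigr).$$
On the boundary of this domain we eventually have $|h-h_0|\le g$. By
\eqref{eq:MA} the Monge-Amp\`ere densities of
$\Phi+|w|^2+\delta(h_0\pm g)$ are $1\mp3\delta s^{-2}+o(\delta)$. So
$|h-h_0|\le g$ inside, by the comparison principle. At $w=w_0$ we have
$g\le Cs+3s^2$, and the claim follows.

Up to degree two, the invariant harmonic polynomials are spanned by the
real and imaginary parts of $1,w,w^2,b$ and by $\Phi-2|w|^2$ and $\mu$.
The model potential in the new coordinates is $\theta^{-2}$ times
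$$\Phi+|w|^2+(\lambda-1)(\Phi-2|w|^2)+2(\nu-1)\mu+O(\delta^2).$$
So we can cancel the quadratic Taylor polynomial of $h_\infty$. The
remaining error is $C\theta\delta+o(\delta)$ with an absolute constant
$C$. We fix $\theta$ with $C\theta<1/4$.
\end{proof}

\begin{prop}\label{prop:GH}
On bounded subsets of $Z_t$ with $w$ real we have uniformly
$$dd^c\psi=(1+o(1))\,dd^c(\Phi+|w|^2).$$
\end{prop}
\begin{proof}
We have $(dd^c\psi)^3=|J|^2dV_0$, where $J$ is holomorphic and
$J/J(0)\to1$. By \eqref{eq:cone} and the continuity of the
Monge-Amp\`ere operator, $|J(0)|\to1$. Away from the axis the claim is
Savin's theorem. So it holds on $\{\Phi\ge r^2/8\}$ if $r\to0$ slowly
enough.

Center at a real $w_0$ and dilate by $1/r$. After rescaling $w$ by a
factor $1+o(1)$ we have a configuration of size $(o(1),o(1))$. Apply
Lemma~\ref{lem:improve} until $\eta$ exceeds $\delta_0$. The numbers
$\delta$ decrease geometrically, so the accumulated factors
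$\lambda,\nu$ are $1+o(1)$. At each step Savin's theorem gives the claim
on $\{w=w_0,\ \theta^2/8\le\Phi\le1/4\}$. At the last step the whole
configuration has bounded geometry, and it gives the claim on
$\{w=w_0,\ \Phi\le1/4\}$. These regions cover the slice, and the
estimates are uniform in $w_0$.
\end{proof}

\subsection{Deformations of the real torus}
Let $v$ be the harmonic function on $R_+\cong T^2\times[0,1]$ with
boundary values $0$ and $1$. By odd reflection under $r_a$, the form $dv$
extends to a harmonic $1$-form on $R$ with periods in $2\Z$. For small
$s$ let $R_s$ be the special Lagrangian deformation of $R$ given by the
cohomology class $s[dv]$.

\begin{prop}\label{prop:cross}
If $t$ is small, $R_s$ meets $R$ for all sufficiently small $s$.
\end{prop}
\begin{proof}
Near $o$ we use the coordinates $\xi=(b+i\mu)/\eta\in\C$ and $w\in\R$ on
$R_+$. The boundary $U+V=0$ lies over the segments $[b_1,b_2]$ and
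$[b_3,b_4]$ of the line $\mu=0$. So a slice $w=\mathrm{const}$ is a plane
with two slits, and $\xi$ is conformal for the Gibbons-Hawking metric on
it. It suffices to prove the claim along a subsequence of any sequence
$t\to0$.

{\it Step 1: the outer limit.} Away from the axis, $R_+$ converges to the
flat space $(\R^2/{\pm1})\times\R$ minus its axis. A limit of $v$ is a
bounded harmonic function there, hence a constant $v_\infty$.

{\it Step 2: the inner limit.} Divide the metric by $\eta$. By
Proposition~\ref{prop:GH}, near the slits of the slice $w$ the manifold
$R_+$ converges to the product of a line with
$$\Sigma_w=\C\setminus\bigl([\beta_1(w),\beta_2(w)]\cup
[\beta_3(w),\beta_4(w)]\bigr).$$
A limit of $v$ is a bounded harmonic function with values $0$ and $1$
over the two slits. Planar Brownian motion hits the slits almost surely,
so there is only one such function. It is the harmonic measure $v_w(\xi)$
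of one slit. Thus $v(\xi,w)\to v_w(\xi)$ uniformly for bounded $\xi$ and
$w$.

Put $m(w)=v_w(\infty)$. By \eqref{eq:roots}, $m(-w)=1-m(w)$, and
$m(w)\to1/2$ as $|w|\to\infty$. For $w\ne0$ the slits have different
lengths, since the roots sum to zero and the quartic is not even. Let
$\iota$ be the point reflection about the midpoint of the gap, and let
$h$ be the harmonic measure of the longer slit. By the minimum principle
$h+h\circ\iota>1$ at infinity. Hence $m(w)\neq1/2$ for $w\ne0$.

Replacing $v$ by $1-v$ if necessary, assume $v_\infty\le1/2$. We can then
choose $w_-<w_0<w_+$ and $\lambda'<\lambda$ with
$$\max\{v_\infty,\,m(w_-),\,m(w_+)\}<\lambda'<\lambda<m(w_0).$$
Fix $L$ so large that $v_{w_0}>\lambda$ and $v_{w_\pm}<\lambda'$ for
$|\xi|\ge L$.

{\it Step 3: the neck.} For $w$ near $w_\pm$ the function
$(v-\lambda')_+$ vanishes near $|\xi|=L$. Restrict it to $|\xi|\ge L$ and
extend by zero. On $|\xi|\ge L$ the metric is uniformly equivalent to
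$|\eta\xi|^{-1}|d(\eta\xi)|^2+dw^2$, which is bi-Lipschitz to $\R^3$. So
we have a bounded subsolution of a uniformly elliptic equation in
divergence form. It tends to $0$ in measure by Step~1, hence locally
uniformly by Moser's estimate. Thus $v<\lambda$ on
$\{w=w_\pm,\ L\le|\xi|\le1/\eta\}$.

{\it Step 4: two linked loops.} The loop $\Gamma_+=\{w=w_0,\ |\xi|=L\}$
lies in $\{v>\lambda\}$. By the proof of Lemma~\ref{lem:torus}, the part
of the slice $w=w_0$, $u>0$ of $R_+$ outside $\Gamma_+$ is a disc $E$.

We construct a loop $\Gamma_-$ in $\{v<\lambda\}$. By the maximum
principle the sets $\{v_{w_\pm}<\lambda\}$ are connected. So, starting on
the boundary torus $\{v=0\}$, we can go in the slice $w=w_-$ to
$|\xi|=L$. Continue through the neck to $|\xi|=1/\eta$. Then move from
$w_-$ to $w_+$, which Step~1 allows. Descend in the same way to $\{v=0\}$
and return inside this torus. The resulting loop crosses $E$ exactly
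once.

Suppose that $R_s$ is disjoint from $R$. It is the graph of a closed form
$s\vartheta_s$ without zeros, where $[\vartheta_s]=[dv]$ and
$\vartheta_s\to dv$. On the corresponding infinite cyclic cover
$\tilde R$, a primitive $\tilde v$ of $\vartheta_s$ is a proper
submersion onto $\R$. So $\{\tilde v>\lambda\}\subset\tilde R$ is a
homotopy equivalence. On a lift of $R_+$ we may take $\tilde v$ uniformly
close to $v$. Then $\Gamma_+$ lies in $\{\tilde v>\lambda\}$ and, being
contractible, bounds a singular disc $E'$ there. This disc misses
$\Gamma_-$. The sphere $E\cup E'$ has intersection number $\pm1$ with
$\Gamma_-$, which contradicts $\pi_2(T^3)=0$.
\end{proof}

\begin{thm}\label{thm:main}
The algebraic family $Z_t$ is a maximal degeneration of smooth quintic
threefolds. For all small $t>0$ the Ricci-flat metric on $Z_t$ admits no
special Lagrangian fibration with fibers in the vanishing class $\gamma$.
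More generally, given $A$, for all small $t>0$ it admits none whose
fibers have volume at most $A$ times that of the vanishing torus $R$.
\end{thm}
\begin{proof}
Maximality was shown in Section~2.3. Suppose there is a fibration of
class $\gamma$. By Proposition~\ref{prop:fiber} the torus $R$ is a fiber.
By Lemma~\ref{lem:component} so are the tori $R_s$, and for $s\neq0$ they
differ from $R$. Distinct fibers are disjoint, which contradicts
Proposition~\ref{prop:cross}.

Now suppose only that the volume bound holds. Take a smooth fiber $L$
passing within distance $1$ of $p_t$ in the metric $T\omega$. By
Lemma~\ref{lem:flat} and monotonicity, $L$ lies in a bounded nearly flat
region of $\U$. Up to orientation its class is $n\gamma$ with
$1\le n\le A$. So $\pi_1(L)$ has index $n$ in $\pi_1(\U)$, and $L$ has
$n$ disjoint lifts to the corresponding cover. As in Step~3 of that lemma
they all converge smoothly to the same flat torus. A primitive of
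$\omega$ on $\U$ has the same periods on all lifts. So each is the graph
of an exact form over any other, and they intersect. Hence $n=1$, and we
are in the previous case.
\end{proof}

\begin{remark}
A quintic has only one K\"ahler class up to scale, so the theorem covers
every Ricci-flat K\"ahler metric on $Z_t$. It does not contradict the
limiting conjectures of \cite{GW,KS} studied in \cite{HZ}, since these do
not ask for special Lagrangian fibers near the discriminant.
\end{remark}

\end{document}
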